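\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\qed}{\mbox{}\hfill Q.E.D.\par\medskip}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\Mo}{M_{1}^{\sharp}}
\newcommand{\Minf}{M_{1,\infty}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\power}{\mathcal{P}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\cof}{\mathrm{cf}}

\begin{document}

\title{The $\Sigma^1_4$-Correctness of the Core Model\\ using the Stages of the Game Quantifier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The core model $K$ is shown to be $\Sigma^1_4$-correct when the universe is closed under $M_1^\sharp$ and $M_2^\sharp$ does not exist. Correctness is approached through stages of definability with the game quantifier, and these are compared with the levels of a mouse. If $K$ were incorrect, the iterability of its levels would be certified at a bounded stage. We prove that a mouse so certified has at most $\lambda$ subsets of any infinite cardinal $\lambda$, which contradicts weak covering.
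\end{abstract}

\section{Introduction}

We answer the following question of core model theory ({\em cf.}\ \cite{SchSt}).\footnote{Keywords: core model, correctness, Spector class, Martin--Solovay tree; Classifications: 03E45, 03E15, 03E55.}

\begin{quote}
Suppose that the universe is closed under $X\mapsto \Mo(X)$, but that $M_2^\sharp$ does not exist. Must $K$ be $\Sigma^1_4$-correct?
\end{quote}

A model is {\em $\Sigma^1_n$-correct} if it agrees with $V$ on $\Sigma^1_n$ statements about its reals. One level down the matter is well understood. Under suitable closure assumptions on $V$, Jensen proved the $\Sigma^1_3$-correctness of the Dodd--Jensen core model (see \cite{DJK}). Mitchell \cite{Mi}, and Steel and Welch \cite{StW}, extended this to larger core models, and Steel, drawing on an idea of Hjorth \cite{Hj}, reached the core model below one Woodin cardinal (\cite{St96}, \S7). At the other end, if $M_2^\sharp$ does exist then $M_2$ is $\Sigma^1_4$-correct, by a theorem of Woodin (see \cite{St95}). For the region in between, the closest work known to us is that of Schindler \cite{Sch06}. He builds $K$ in the presence of Woodin cardinals and derives its optimal correctness from an additional assumption, the {\em Iterability Inheritance Hypothesis}. We shall need no such assumption.

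Our argument has a loose parallel in Welch \cite{We}. There a correct model is reached in stages, by iterating definability with the game quantifier $\Game$ as evaluated in $V$, and the stages are then located in mice. Notions of definability are treated as Spector classes, and compared by asking whether one lies in the self-dual part of another. Welch starts from mice already known to be correct, whereas here correctness is the conclusion. The Spector class $\Game\Sigma^1_2=\Pi^1_3$ is ramified into stages by a norm. If an $\Mo$-closed mouse omits a $\Pi^1_3$ singleton $x$, then the iterability of its levels has been certified by the stage at which $x$ appears. Those levels thus have codes in a single $\Delta^1_3(x)$ set of mice. Section 2 sets this up.

The main work is to show that the members of such a set are thin. In Section 3 we code their membership relations by one relation on the ordinal $u_\omega$, and in Section 4 we count the traces of such relations. The outcome is:

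\medskip
\noindent{\bf Theorem \ref{thin}} {\em Assume $V_\Omega$ is closed under $\Mo$. Let $Q\in V_\Omega$ be a premouse, $z$ a real, and $h$ generic over $V$ for $\Col(\omega,Q)$. Suppose that in $V[h]$ some $\Sigma^1_3(z)$ set of codes of mice contains a code of $Q$. Then, in $V$, $|\power(\lambda)\cap Q|\leq\lambda$ for every infinite cardinal $\lambda$.}
\medskip

The counting argument makes no attempt to recognise the levels of $K$ among other mice. For this reason strong cardinals and overlapping extenders cause it no difficulty. In Section 5 we deduce:

\medskip
\noindent{\bf Theorem \ref{main}} {\em Let $\Omega$ be measurable, let $V_\Omega$ be closed under $\Mo$, and suppose that $M_2^\sharp$ does not exist. Then $K$ is $\Sigma^1_4$-correct.}
\medskip

The measurable is there only so that the usual construction of $K$ may be quoted. Theorem \ref{weasel} does without it, and needs just one correctly computed successor cardinal. The last section returns to the ramified hierarchy and lists two questions.

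\section{Mice and the stages of the game quantifier}

We work in $ZFC$, with premice and iteration trees as in \cite{St10}. Let $\Omega$ be an inaccessible cardinal, or $On$. Our standing assumption is:
$$(\dagger)\quad \mbox{for every } X\in V_\Omega,\ \Mo(X) \mbox{ exists and is iterable for trees in } V_\Omega .$$
The following consequences are standard (see \cite{St95}, \cite{Ne}, \cite{MSW}, and \cite{Mo} 4D, 6B, 6C).

\medskip
\noindent (a) $(\dagger)$ persists to extensions by forcings in $V_\Omega$, with $\Mo(X)$ unchanged. Suppose $Q\in V_\Omega$ is a premouse, $h$ is $\Col(\omega,Q)$-generic, and $y$ is the code of $Q$ given by $h$. Then $M_1(y)$ and $M_1(Q)[h]$ have the same reals.

\smallskip
\noindent (b) Boldface $\Pi^1_2$ determinacy holds. Hence $\Pi^1_3=\Game\Sigma^1_2$ has the norm and uniformisation properties, and is closed under the quantifier $\exists b\in\Delta^1_3(t)$.

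\smallskip
\noindent (c) Every $\Delta^1_3(y)$ real is in $M_1(y)$. A transitive model of a large enough fragment of $ZFC$ which is closed under the true $\Mo$ operator is $\Sigma^1_3$-correct, as are its set generic extensions. In particular $\Sigma^1_3$ statements are absolute between $V$ and the extensions in (a).

\begin{definition}
A premouse is {\em properly 2-small} if it is passive, 2-small, and a model of $ZFC^-$ + ``there is a largest cardinal'' + ``there are no Woodin cardinals''.
\end{definition}

For a countable such $P$ we use an iteration game with $\omega$ rounds. In each round a normal tree is built, Player $I\!I$ choosing the branches. Player $I$ ends the round at a countable stage, on pain of losing, and picks a properly 2-small initial segment of the last model to start the next round. Player $I\!I$ must keep all models wellfounded. If $\omega$ rounds are completed, she wins provided that a proper initial segment was picked only finitely often and the direct limit is wellfounded.

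From now on a {\em mouse} is a countable properly 2-small premouse for which $I\!I$ wins this game. A premouse of any size is {\em countably iterable} if all countable premice elementarily embeddable into its levels are $(\omega,\omega_1,\omega_1)$-iterable. Those among them which are properly 2-small are then mice.

The next three lemmas are variants of well known facts.

\begin{lemma}\label{complexity}
The set of codes of mice is $\Pi^1_3$. A mouse $P$ has a unique strategy for countable normal trees. Being a countable tree on $P$ according to this strategy is, uniformly, a $\Pi^1_2$ condition on codes.
\end{lemma}

\pf Let $\T$ be a countable normal tree of limit length on a properly 2-small premouse, let $b$ be a cofinal wellfounded branch, and let $\delta=\delta(\T)$. The Q-structure $\Q(b,\T)$ exists, since either $b$ drops, or its model has a largest cardinal and no Woodin cardinals. By 2-smallness, $\delta$ is a cutpoint of $\Q(b,\T)$, and $\Q(b,\T)$ is 1-small above $\delta$.

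Call $b$ {\em correct} if $\Q(b,\T)$ is $\omega_1$-iterable above $\delta$. Call it {\em plausible} if $\Q(b,\T)$ satisfies above $\delta$ the weaker $\Pi^1_2$ iterability condition of \cite{St95}. By the comparison lemma of that paper, a correct branch and a plausible branch have the same Q-structure, and so they are equal (\cite{St10}, \S6). Any iteration strategy chooses correct branches. This gives the last two assertions, since a tree on a mouse follows the strategy just when all its chosen branches are plausible.

A tree on $\Q(b,\T)$ above $\delta$ has at most one cofinal wellfounded branch, as its Q-structure is a level of $L$ over its common part. So $b$ is correct iff every countable putative such tree has a wellfounded last model or a cofinal wellfounded branch. This is $\Pi^1_3$. A correct branch is the only plausible one, so it is $\Delta^1_3$ in any code for $\T$. By (b), ``$\T$ has a correct branch'' is therefore $\Pi^1_3$.

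Finally, $P$ is a mouse iff for every countable putative play in which only plausible branches are chosen, $I\!I$ has not lost, and if the play ends in a tree of limit length then that tree has a correct branch. This too is $\Pi^1_3$. \qed

By $(\dagger)$ and the usual reflection to a countable hull, the strategy extends to trees of length $\omega_1$. Hence the coiteration of two mice terminates at a countable stage.

\begin{lemma}\label{generic}
If $Q\in V_\Omega$ is properly 2-small and countably iterable, then $Q$ is a mouse in any extension by $\Col(\omega,Q)$.
\end{lemma}

\pf Let $N$ be the transitive collapse of a countable, sufficiently elementary, substructure of $V_\Omega$ containing $Q$, and let $\bar Q$ be the image of $Q$. Then $\bar Q$ is a mouse. By (c) and Lemma \ref{complexity} it is a mouse in every extension of $N$ by $\Col(\omega,\bar Q)$. Now use elementarity. \qed

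\begin{definition}
Let $P,P'$ be mice, $a\in P$ and $a'\in P'$. Put $(P',a')\prec(P,a)$ if there are a countable normal tree on $P$ according to its strategy, with last model $R$, and an elementary $\sigma:P'\to S\trianglelefteq R$, such that either

(i) $S$ is a proper initial segment of $R$; or

(ii) $S=R$ and $\sigma(a')<_R i(a)$.

\noindent Here $<_R$ is the order of construction and $i:P\to R$ is the iteration map.
\end{definition}

In case (ii) $R$ satisfies $ZFC^-$, so the main branch has not dropped and $i$ is defined.

\begin{lemma}\label{order}
The relation $\prec$ is wellfounded. If $(P,a)$ and $(P',a')$ are $\prec$-incomparable, then the coiteration of $P$ with $P'$ ends in a common model, neither main branch drops, and the iteration maps satisfy $i(a)=i'(a')$.
\end{lemma}

\pf Any other outcome of the coiteration witnesses $\prec$ in one direction, which gives the second assertion.

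The first is the argument of the Dodd--Jensen Lemma. Suppose that $(P_{n+1},a_{n+1})\prec(P_n,a_n)$ for all $n$, as witnessed by $\T_n,R_n,S_n,\sigma_n$. Let $P_0^*=P_0$ and $\pi_0=\mathrm{id}$. Given an elementary $\pi_n:P_n\to P^*_n$, copy $\T_n$ onto $P_n^*$, with last copy map $\tau_n:R_n\to R_n^*$. Let $P^*_{n+1}=\tau_n(S_n)$, or $R_n^*$ if $S_n=R_n$, and let $\pi_{n+1}=\tau_n\circ\sigma_n$.

By uniqueness, the strategy of $P_n$ is the pullback of that of $P_n^*$. So this is a play on $P_0$ which $I\!I$ wins, and case (i) occurs only finitely often. Thereafter $\pi_{n+1}(a_{n+1})$ lies below the image of $\pi_n(a_n)$ under the iteration map. The direct limit is then illfounded, a contradiction. \qed

We come to the stages. The next lemma does for us the work of the Spector Criterion ({\em cf.}\ \cite{We}, \S5).

\begin{lemma}\label{stage}
Let $C$ be a $\Pi^1_3$ set of reals and $x$ a $\Pi^1_3(a)$ singleton. There is a $\Delta^1_3(x\oplus a)$ set $B\subseteq C$ which contains every $y\in C$ such that $x\notin\Delta^1_3(y\oplus a)$.
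\end{lemma}

\pf Let $\varphi$ be a $\Pi^1_3(a)$ norm on $G=(\{0\}\times C)\cup\{(1,x)\}$. Let
$$B=\{y\in C\mid \varphi(0,y)\leq\varphi(1,x)\}.$$
This set is $\Delta^1_3(x\oplus a)$. If $y\in C\setminus B$, then
$$\{x\}=\{x'\mid (1,x')\in G\wedge \varphi(1,x')\leq\varphi(0,y)\}$$
is $\Sigma^1_3(y\oplus a)$, and so $x\in\Delta^1_3(y\oplus a)$. \qed

\section{Admissible sets over the Martin--Solovay tree}

Let $u_n$ be the $n$'th uniform indiscernible, $u_\omega=\sup_n u_n$, and $T_2$ the Martin--Solovay tree on $\omega\times u_\omega$. For a real $y$ let
$$\A_y=L_{\kappa_3^y}[T_2,y]$$
be the least admissible set containing $T_2$ and $y$. Every $\Sigma^1_3(y)$ set is the projection of a tree on $\omega\times u_\omega$ which belongs to $\A_y$. If $y\leq_T y'$ then $\A_y\subseteq\A_{y'}$. Let $\Minf(y)$ be the direct limit of the non-dropping iterates of $M_1(y)$ by countable trees. Its Woodin cardinal is $u_\omega$.

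We quote three theorems. The first two need only boldface $\Delta^1_2$ determinacy.

\begin{theorem}[Becker--Kechris \cite{BK}, Kechris--Martin \cite{KM}]\label{bkm}
A set $D\subseteq u_\omega\times\re$ is $\Pi^1_3$ in the sharp codes for ordinals iff there is a $\Sigma_1$ formula $\psi$ such that for all $\alpha,y$:
$$(\alpha,y)\in D\iff \A_y\models\psi(T_2,\alpha,y).$$
\end{theorem}

Thus $\Sigma^1_3$ properties of $y$ are uniformly $\Pi_1$ over $\A_y$. Since $\Sigma^1_3$ is closed under existential real quantification, we also have for any $\Pi_1$ formula $\psi$:
$$(*)\quad \{\alpha<u_\omega\mid\exists w\in\re\ \ \A_{z\oplus w}\models\psi(T_2,\alpha,z,w)\}\ \mbox{ is $\Pi_1$ over }\A_z .$$

\begin{theorem}[Zhu \cite{Zhu}, relativised to $y$]\label{zhu}
$\A_y\cap V_{u_\omega}$ is the universe of $\Minf(y)|u_\omega$.
\end{theorem}

\begin{theorem}[Steel, Schlutzenberg; see \cite{Schl}]\label{normal}
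$\Minf(y)$ is the last model of a single normal iteration tree on $M_1(y)$.
\end{theorem}

This last is an instance of full normalisation for stacks: after generically enumerating the reals in order type $\omega_1$, the direct limit is that of a linear stack. We need Theorems \ref{zhu} and \ref{normal} only for the next lemma. It is the analogue of the fact that no successor cardinal of $L[y]$ survives in $L[y^\sharp]$.

\begin{lemma}\label{small}
Let $y'$ be the real $\Mo(y)$, and let $\omega\leq\rho<u_\omega$. There is in $\A_{y'}$ a sequence $\langle X_\xi\mid\xi<\rho\rangle$ of subsets of $\rho$ in which every member of $\power(\rho)\cap\A_y$ occurs.
\end{lemma}

\pf Regard the tree $\T$ of Theorem \ref{normal} as a tree on $M_1(y)$ cut off at its Woodin cardinal. Let its models be $R_\beta$ and its extenders $E_\beta$. Let $\alpha$ be least such that $\mathrm{lh}(E_\alpha)>\rho$ or $R_\alpha$ is the last model. Then $\alpha\leq\rho$. By Theorem \ref{zhu} and the agreement of models in a normal tree,
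$$\power(\rho)\cap\A_y=\power(\rho)\cap \Minf(y)\subseteq R_\alpha .$$

Let $N=\Minf(y')$, an inner model of $ZFC$. As $y'\in N$, the premouse $R_0$ is in $N$ and is countable there. By Theorem \ref{zhu} for $y$ and for $y'$, we have $\Minf(y)|\xi\in N$ for all $\xi<u_\omega$.

We claim that $N$ can reconstruct $\T\rest(\alpha+1)$. Each $E_\beta$ with $\beta<\alpha$ is the least disagreement of $R_\beta$ with $\Minf(y)|(\rho+1)$. At a limit $\beta\leq\alpha$, the ordinal $\delta(\T\rest\beta)\leq\rho$ is not Woodin in $\Minf(y)$. By 1-smallness its Q-structure is a level of $L$ over the common part. The branch chosen by $\T$ is the only one with that Q-structure, in any generic extension. So it lies in $N$, by $\Sigma^1_1$ absoluteness and the homogeneity of the collapse. This proves the claim.

All extenders used in $\T\rest(\alpha+1)$ have length at most $\rho$. Hence $R_\alpha$ has cardinality at most $|\rho|$ in $N$, and $N$ contains a sequence as required. This sequence has rank below $u_\omega$, so by Theorem \ref{zhu} it is in $\A_{y'}$. \qed

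The next lemma is an effective form of the proof of the Kunen--Martin Theorem. The idea of representing a $\Delta^1_3$ prewellordering on $u_\omega$ goes back to Kechris, and Zhu \cite{Zhu} uses it for the iterates of $M_1$.

\begin{lemma}\label{rank}
Let $\lhd$ be a wellfounded $\Sigma^1_3(z)$ relation on reals. There is a map $\nu:\re\to u_\omega$ such that $w'\lhd w$ implies $\nu(w')\neq\nu(w)$. Moreover ``$\nu(w)=\alpha$'' is uniformly $\Delta_1$ in $T_2,z$ over the admissible sets containing $T_2$, $z$ and $w$.
\end{lemma}

\pf Take a tree $U$ on $\omega\times\omega\times u_\omega$, obtained in the usual way from $T_2$ and $z$, such that $w'\lhd w$ iff $(w,w',f)\in[U]$ for some $f$. For a real $w$ define a tree $U_w$. Its nodes at level $n$ are the sequences $\langle(s_1,t_1),\ldots,(s_n,t_n)\rangle$ such that, writing $s_0=w\rest n$, for $1\leq i\leq n$ we have
$$|s_i|=|t_i|=n-i+1\quad\mbox{and}\quad (s_{i-1}\rest(n-i+1),\,s_i,\,t_i)\in U .$$
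A node extends one at a lower level if it does so in each coordinate of the latter. Define $U^*$ in the same way, except that a node now also specifies an arbitrary $s_0\in\omega^n$. An infinite branch of $U^*$ would yield an infinite $\lhd$-descending sequence. So $U^*$ is wellfounded, and each $U_w$ embeds into it. Let $r(w)$ be the rank of the root of $U_w$.

Suppose $(w,w',f)\in[U]$. Prefixing $(w'\rest(n+1),f\rest(n+1))$ to a node of $U_{w'}$ at level $n$ gives a node of $U_w$ at level $n+1$. This map preserves proper extension and sends the root to level $1$. Hence $r(w')<r(w)$.

Every ordinal up to the rank of the root of $U^*$ is the rank of some node of $U^*$. Code these nodes by ordinals below $u_\omega$, using G\"odel pairing, and let $\nu(w)$ be the least code of a node of rank $r(w)$. The definability follows because an admissible set contains the rank function of each wellfounded tree belonging to it. \qed

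A {\em marked code} for $(P,a)$ is a real consisting of a code for $P$ together with the integer which names $a$ in it.

\begin{lemma}\label{coding}
Let $B$ be a $\Sigma^1_3(z)$ set of codes of mice. There are a map $\nu:\re\to u_\omega$, definable from $z$, and a relation $E\subseteq u_\omega\times u_\omega$ in $\A_z$, with the following property. Whenever $v,w$ are marked codes for $(P,a)$ and $(P,b)$ whose underlying codes are in $B$,
$$a\in b\iff(\nu(v),\nu(w))\in E .$$
\end{lemma}

\pf Let $\lhd$ be the relation induced by $\prec$ on those marked codes whose underlying codes are in $B$. It is $\Sigma^1_3(z)$ by Lemma \ref{complexity} and wellfounded by Lemma \ref{order}. Let $\nu$ be given by Lemma \ref{rank}.

Let $E^+$ be the set of pairs $(\nu(v),\nu(w))$ for $v,w$ as in the statement with $a\in b$. Define $E^-$ likewise with $a\notin b$. The conditions on $v$ and $w$ are $\Sigma^1_3(z)$. So by $(*)$, with pairs of ordinals coded as single ordinals, both $E^+$ and $E^-$ are $\Pi_1$ over $\A_z$.

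They are disjoint. For suppose that $(P,a,b)$ and $(P',a',b')$ give rise to the same pair of ordinals. Then $(P,a)$ and $(P',a')$ are $\prec$-incomparable, as are $(P,b)$ and $(P',b')$. By Lemma \ref{order} the maps of the coiteration of $P$ with $P'$ satisfy $i(a)=i'(a')$ and $i(b)=i'(b')$. Thus $a\in b$ iff $a'\in b'$.

The complements of $E^+$ and $E^-$ are therefore $\Sigma_1$ over $\A_z$, and together cover $u_\omega\times u_\omega$. By $\Sigma_1$-Collection some level of $\A_z$ contains, for every pair, a witness to its membership in one of these complements. Let $E$ consist of the pairs having a witness in that level to being outside $E^-$. Then $E\in\A_z$, $E^+\subseteq E$, and $E\cap E^-=\varnothing$. \qed

\section{Counting traces}

In this section we fix a premouse $Q\in V_\Omega$, a real $z\in V$, and $h$ generic over $V$ for $\Col(\omega,Q)$. By (a), everything above applies in $V[h]$. We adopt the following convention.

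\begin{quote}
{\em The ordinals $u_n$, the tree $T_2$ and the sets $\A_y$ are those of $V[h]$. Cardinalities and cofinalities are those of $V$.}
\end{quote}

Let $z_0=z$ and $z_{k+1}=\Mo(z_k)$. The sequence $\langle z_k\mid k<\omega\rangle$ is in $V$. Write $\A^k$ for $\A_{z_k}$. Since $T_2$ is definable in $V[h]$, the homogeneity of the collapse gives $T_2\in V$, and so $\langle\A^k\mid k<\omega\rangle\in V$. In the same way $\langle u_n\mid n<\omega\rangle\in V$.

For $\Y\subseteq\power(\rho)$ and $\beta<\rho$, the {\em trace} of $\beta$ on $\Y$ is $\{Y\in\Y\mid\beta\in Y\}$. A family of size $\lambda$ may in general have $2^\lambda$ traces. Families drawn from the $\A^k$ have far fewer, even when the family itself belongs to none of them.

\begin{lemma}\label{traces}
Let $\lambda$ be an infinite cardinal, $\rho<u_\omega$ and $k<\omega$. Suppose $\Y\in V$, $\Y\subseteq\power(\rho)\cap\A^k$ and $|\Y|\leq\lambda$. Then the ordinals below $\rho$ have at most $\lambda$ distinct traces on $\Y$.
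\end{lemma}

\pf We argue in $V$, by induction on $\rho$, for all $k$ and $\Y$ at once. For $\rho'<\rho$, the inductive hypothesis for $\{Y\cap\rho'\mid Y\in\Y\}$ shows that the ordinals below $\rho'$ have at most $\lambda$ traces on $\Y$. This disposes of the cases where $\rho$ is $0$, a successor, or a limit of cofinality at most $\lambda$.

So suppose $\cof(\rho)>\lambda$. By Lemma \ref{small} take $\langle X_\xi\mid\xi<\rho\rangle\in\A^{k+1}$ listing all of $\power(\rho)\cap\A^k$. Then $\Y=\{X_\xi\mid\xi\in I\}$ for some $I\subseteq\rho$ with $|I|\leq\lambda$. Choose an infinite $\bar\rho<\rho$ with $I\subseteq\bar\rho$. For $\beta<\rho$ let
$$D_\beta=\{\xi<\bar\rho\mid\beta\in X_\xi\}\in\power(\bar\rho)\cap\A^{k+1}.$$
The trace of $\beta$ on $\Y$ is determined by $D_\beta\cap I$.

By Lemma \ref{small} again, take $\langle Z_\zeta\mid\zeta<\bar\rho\rangle\in\A^{k+2}$ listing all of $\power(\bar\rho)\cap\A^{k+1}$. Each $D_\beta$ is some $Z_\zeta$, so it suffices to count the sets $Z_\zeta\cap I$. For $\xi\in I$ let
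$$Y'_\xi=\{\zeta<\bar\rho\mid\xi\in Z_\zeta\}\in\power(\bar\rho)\cap\A^{k+2}.$$
Then $Z_\zeta\cap I$ is determined by the trace of $\zeta$ on $\{Y'_\xi\mid\xi\in I\}$. By the inductive hypothesis at $\bar\rho$, with $k+2$ in place of $k$, there are at most $\lambda$ such traces. \qed

\begin{theorem}\label{thin}
Assume $(\dagger)$. Let $Q\in V_\Omega$ be a premouse, $z$ a real, and $h$ generic over $V$ for $\Col(\omega,Q)$. Suppose that in $V[h]$ some $\Sigma^1_3(z)$ set of codes of mice contains a code of $Q$. Then, in $V$, $|\power(\lambda)\cap Q|\leq\lambda$ for every infinite cardinal $\lambda$.
\end{theorem}

\pf Let $B$ be the given set, and obtain $\nu$ and $E$ from Lemma \ref{coding} in $V[h]$. For $a\in Q$ let $e(a)$ be the least value of $\nu(w)$, as $w$ ranges over the marked codes for $(Q,a)$ with underlying code in $B$. The function $e:Q\to u_\omega$ is definable in $V[h]$ from $Q$ and $z$. By homogeneity $e\in V$. For all $a,b\in Q$,
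$$a\in b\iff(e(a),e(b))\in E .$$

Suppose $|\power(\lambda)\cap Q|>\lambda$, so that in particular $\lambda\subseteq Q$. For some $n$ the set
$$F=\{b\in\power(\lambda)\cap Q\mid e(b)<u_n\}$$
has size greater than $\lambda$. For $\xi<\lambda$ let $Y_\xi=\{\beta<u_n\mid(e(\xi),\beta)\in E\}$. Each $Y_\xi$ is in $\A^0$, and $\Y=\{Y_\xi\mid\xi<\lambda\}$ is in $V$. For $b\in F$ we have
$$b=\{\xi<\lambda\mid e(b)\in Y_\xi\}.$$
So the ordinals $e(b)$, for $b\in F$, have pairwise distinct traces on $\Y$. This contradicts Lemma \ref{traces} with $\rho=u_n$. \qed

\section{The correctness of the core model}

\begin{theorem}\label{singleton}
Assume $(\dagger)$. Let $Q\in V_\Omega$ be properly 2-small and countably iterable, with $|\power(\lambda)\cap Q|>\lambda$ for some infinite cardinal $\lambda$. Then for each real $a\in Q$, every nonempty $\Pi^1_3(a)$ set of reals has a member in $M_1(Q)$.
\end{theorem}

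\pf The Uniformisation Theorem gives a $\Pi^1_3$ formula $\psi(v,a)$ whose unique solution $x$ lies in the given set. This formula has at most one solution in any model of boldface $\Delta^1_2$ determinacy. Let $h$ be $\Col(\omega,Q)$-generic over $V$. By (a)--(c), $x$ is still a $\Pi^1_3(a)$ singleton in $V[h]$.

Work in $V[h]$, and let $C$ be the $\Pi^1_3$ set of codes of mice. Let $y$ be the code of $Q$ given by $h$. By Lemma \ref{generic}, $y\in C$. Let $B\subseteq C$ be the $\Delta^1_3(x\oplus a)$ set of Lemma \ref{stage}. As $x\oplus a\in V$, Theorem \ref{thin} shows that $y\notin B$. Hence $x\in\Delta^1_3(y\oplus a)$. But $a$ is arithmetic in $y$, so $x\in\Delta^1_3(y)$.

By (c) and (a), $x\in M_1(Q)[h]$. Take a name $\tau\in M_1(Q)$ for $x$, and $p\in h$ forcing over $V$ that $\tau=\check x$. Then $x=\{n\mid p\Vdash\check n\in\tau\}$, which is in $M_1(Q)$. \qed

\begin{theorem}\label{weasel}
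Assume $(\dagger)$. Let $W$ be a countably iterable 2-small premouse of height $\Omega$, which has no Woodin cardinals and is closed under $\Mo$. Suppose $(\lambda^+)^W=\lambda^+$ for at least one infinite cardinal $\lambda<\Omega$. Then $W$ is $\Sigma^1_4$-correct.
\end{theorem}

\pf By (c), $W$ is $\Sigma^1_3$-correct. So $\Sigma^1_4$ statements pass upwards from $W$ to $V$.

Conversely, suppose $\exists x\,\theta(x,a)$ holds in $V$, where $\theta$ is $\Pi^1_3$ and $a\in W$. The premouse $Q=W|\lambda^+$ contains $a$ and satisfies the hypotheses of Theorem \ref{singleton}. So $\theta(x,a)$ holds for some $x\in M_1(Q)$. As $\Mo(Q)\in W$, we have $x\in W$. By $\Sigma^1_3$-correctness, $W\models\theta(x,a)$. \qed

Now let $\Omega$ be measurable, assume $(\dagger)$, and suppose that $M_2^\sharp$ does not exist. The construction of $K$ in \cite{St96} then goes through, with Q-structures supplied by the $\Mo$ operator (see \cite{FMS}, \cite{St02}, \cite{Sch06}). Of the resulting theory we use just the following. $K$ is a countably iterable 2-small premouse of height $\Omega$. It is closed under $\Mo$ and has no Woodin cardinals. It satisfies weak covering in the form that $(\lambda^+)^K=\lambda^+$ for measure one many $\lambda<\Omega$. Theorem \ref{weasel} thus yields:

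\begin{theorem}\label{main}
Let $\Omega$ be measurable, let $V_\Omega$ be closed under $\Mo$, and suppose that $M_2^\sharp$ does not exist. Then $K$ is $\Sigma^1_4$-correct.
\end{theorem}

\section{The ramified hierarchy inside $K$: some conclusions}

Theorem \ref{main} covers the case which Woodin's theorem on $M_2$ leaves out. Taken together they give a statement with no smallness assumption.

\begin{corollary}
If $\Omega$ is measurable and $V_\Omega$ is closed under $\Mo$, then every true $\Sigma^1_4$ sentence has a witness in a countably iterable premouse.
\end{corollary}

Let $P^{\Game\Pi^1_3}_\alpha$ be the stages of the ramified analytical hierarchy of \cite{We}, in which the game quantifier may be applied to $\Pi^1_3$ formulae. Welch observes, under $PD$, that this hierarchy is absolute to $M_2$. When $M_2^\sharp$ is missing, $K$ takes the place of $M_2$.

\begin{corollary}
Under the hypotheses of Theorem \ref{main}, $P^{\Game\Pi^1_3}_\alpha=(P^{\Game\Pi^1_3}_\alpha)^K$ for all $\alpha<\Omega$.
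\end{corollary}

\pf By induction on $\alpha$. A successor step consults $V$ only to ask whether Player $I$ wins certain $\Pi^1_3$ games, whose real parameters are definable over the previous stage. These are $\Sigma^1_4$ questions about reals of $K$. \qed

Lemma \ref{traces} is purely combinatorial, whereas Theorems \ref{bkm} and \ref{zhu} are specific to the third level. This suggests:

\medskip
{\em Question: Let $n>1$, let $V_\Omega$ be closed under $M_n^\sharp$, and suppose that $M^\sharp_{n+1}$ does not exist. Is $K$ then $\Sigma^1_{n+3}$-correct?}
\medskip

Theorem \ref{singleton} puts a $\Pi^1_3$ singleton $x$ into an iterable premouse, but does not show that such a premouse can be found which is $\Delta^1_3$ in $x$. So we have not settled the finer problem known as the $C_3$ conjecture:

\medskip
{\em Question: Assume $PD$. Is every member of the largest countable $\Pi^1_3$ set $\Delta^1_3$-equivalent to a master code of $M_2$?}

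\end{document}
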